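\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[colorlinks]{hyperref}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{proposition}[lemma]{Proposition}
\theoremstyle{definition}
\newtheorem*{remark}{Remark}
\newtheorem*{remarks}{Remarks}
\numberwithin{equation}{section}

\newcommand{\F}{\mathbb{F}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\ket}[1]{|#1\rangle}
\newcommand{\bra}[1]{\langle #1|}
\newcommand{\Enc}{\operatorname{Enc}}
\newcommand{\Cyl}{\operatorname{Cyl}}
\newcommand{\QNC}{\mathsf{QNC}}
\newcommand{\CNOT}{\mathrm{CNOT}}
\newcommand{\CZ}{\mathrm{CZ}}
\newcommand{\CCZ}{\mathrm{CCZ}}

\begin{document}

\title{Noisy Reversible Quantum Circuits Compute $\QNC^1$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study closed noisy quantum circuits: all qubits are prepared at time zero, every gate and every idle step fails with a small constant probability, and there is no intermediate measurement or noiseless classical control. We prove that such circuits of polynomial size compute exactly the Boolean functions in bounded-error $\QNC^1$. This answers a question asked by Aharonov, Ben-Or, Impagliazzo and Nisan in 1996. The main step is a threshold theorem with constant depth overhead in which all classical processing is itself noisy. Given fresh qubits, any circuit of depth $d$ on $n$ qubits, with arbitrary two-qubit gates, can be simulated to error $\varepsilon$ in depth $O(d+\log(n/\varepsilon))$ and width $n\,\mathrm{polylog}(nd/\varepsilon)$. The proof reduces many layers of the circuit to one controlled phase on a state prepared in advance. We realise this phase as a Dehn twist of a non-abelian lattice gauge code, and read the result by coarse graining the code.
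\end{abstract}

\section{Introduction}

A Boolean circuit can be protected against noise of a small constant rate at the price of a constant factor in its depth \cite{vN,Pip}. The quantum threshold theorem \cite{AB,Kit97,KLZ} gives the same protection to quantum circuits, but multiplies the depth by a power of the logarithm of the size. The difference matters most when the computer is closed, that is, when all its qubits are present from the start and the entropy created by the noise cannot be removed. Aharonov, Ben-Or, Impagliazzo and Nisan \cite{ABIN} proved that a useful closed circuit must have size exponential in its depth; see also \cite{BGH}. In the classical case they gave a matching construction, so that noisy reversible circuits of polynomial size compute exactly $\mathsf{NC}^1$. In the quantum case their simulation of $\QNC^1$ has quasi-polynomial size. They ended with two questions. Is the power of closed noisy quantum circuits exactly $\QNC^1$? Can quantum circuits be made noise resistant with a constant blow-up in depth?

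Much of the later work on the time cost of fault tolerance allows a noiseless classical computer. This includes single-shot error correction \cite{Bom}, the constant depth simulation of shallow Clifford circuits \cite{BGKT}, and the schemes with constant space overhead of \cite{NP,HL}. Without this help, the best result known to us is the recent theorem of Anshu, Chen, Liu, Nguyen and Pattison \cite{ACLNP}. They simulate a Clifford$+\CCZ$ circuit of width $n$ and depth $d$ in depth $d\cdot\mathrm{polyloglog}(nd)+O(\log nd)$. They also show that closed noisy circuits of polynomial size simulate constant depth circuits with unbounded fan-out, and hence the quantum part of Shor's algorithm. For a general circuit of logarithmic depth, their bound gives a closed circuit of size $n^{\mathrm{polyloglog}\,n}$.

We answer both questions of \cite{ABIN} in the affirmative. The model is described in Section~\ref{sec:model}. Theorem~\ref{thm:depth} gives depth $O(d+\log(n/\varepsilon))$ for circuits with arbitrary two-qubit gates, and Theorem~\ref{thm:closed} gives the characterisation of $\QNC^1$. The difficulty is that reading an encoded qubit and acting on the result takes a time that grows with the length of the code. We therefore arrange that a bounded number of such readings suffices for a proportionally large number of layers.

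This relies on encoded states that are produced ahead of time, and Section~\ref{sec:prep} constructs them in logarithmic depth. Preparation in advance, and an agreement circuit of linear depth for the classical bits involved, are already central in \cite{ACLNP}. We need quantum outputs, and give a separate construction from concatenated codes.

In Section~\ref{sec:phase} we reduce $k$ layers of a circuit to a Bell measurement, one diagonal phase, one measurement in the $X$ basis, and a classical computation of depth $O(k)$. Pauli corrections are represented by branching programs, as in Speelman's protocol for non-local computation \cite{Spe}. Folkertsma and Speelman \cite{FS} have used gadgets of this kind to flatten $k$ layers to constant depth with unbounded fan-out, and like us they move phases that are linear in a measurement record through Hadamard gates. Their width overhead is $2^{O(k^2)}$. We need $2^{O(k)}$, and obtain it by allowing a deep but input-independent preparation and a phase of high degree.

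Section~\ref{sec:cyl} applies this phase in the presence of noise. By the theorems of Barrington and of Ben-Or and Cleve \cite{Bar,BC}, it is determined by a product of elements of a fixed finite group. We store this product as the holonomy of Kitaev's gauge code \cite{Kit03} around a cylinder. A Dehn twist then produces the phase, and Zhu, Lavasani and Barkeshli \cite{ZLB} showed that such twists have constant depth. Twists stretch errors, so that repeated use of one code is expected to cost a growing number of correction rounds \cite{LZB}. We twist each cylinder only once and then dismantle it, alternating local correction with a coarse graining similar to that of \cite{AV}. The pieces are assembled in Section~\ref{sec:appl}.

\section{Noisy circuits}\label{sec:model}

\subsection{Definitions and statement of the main results}

A circuit is a sequence of layers. In each layer, every live qubit belongs to exactly one \emph{location}, which is a preparation, a gate on one or two qubits, or an idle step. Any two qubits may interact. Given an input $x\in\{0,1\}^n$, a preparation creates a qubit in the state $\ket0$ or in a specified state $\ket{x_i}$. Several copies of the input are thus allowed, as in the constructions of \cite{ABIN}; a single copy would be lost at once with constant probability. Qubits may be discarded. The output qubits are measured in the computational basis at the end, and there is no other measurement. The \emph{width} is the largest number of live qubits and the \emph{size} is the number of locations. A circuit is \emph{closed} if all preparations are in the first layer. Its discarded qubits then idle until the end.

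A \emph{noise of rate $p$} is given by a random set $F$ of faulty locations such that
\[
\Pr(A\subset F)\le p^{|A|}\qquad\text{for every set $A$ of locations.}
\]
After each faulty location an arbitrary unitary, which may depend on $F$, acts on the qubits of that location and on an environment common to all faults. This includes the independent noise of \cite{ABIN}.

\begin{theorem}\label{thm:depth}
There exist constants $p_0>0$, $C<\infty$ and a finite set $\mathcal G$ of one- and two-qubit gates with the following property. Let $U$ be a circuit of depth $d$ on $n$ qubits, made of arbitrary one- and two-qubit unitaries. Let $0<\varepsilon<1/2$ and $L=\log_2(2nd/\varepsilon)$. Then there is a circuit over $\mathcal G$ with
\[
\text{depth}\le C(d+L),\qquad \text{width}\le nL^C,
\]
and with $n$ groups of output qubits, such that for every $x$ and every noise of rate $p_0$, the string of majorities of these groups has a distribution within total variation distance $\varepsilon$ of $v\mapsto|\bra vU\ket x|^2$.
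\end{theorem}

Let $\QNC^1$ be the class of families of Boolean functions computed with error at most $1/3$ by non-uniform noiseless circuits of polynomial size and logarithmic depth, with arbitrary one- and two-qubit gates.

\begin{theorem}\label{thm:closed}
For suitable $p_0$ and $C$, the circuit in Theorem~\ref{thm:depth} can be taken closed, if the bound on its width is replaced by the bound $2^{Cd}(n/\varepsilon)^C$ on its size. Moreover, for $0<p\le p_0$, the following are equivalent for a family of Boolean functions:
\begin{enumerate}
\item it belongs to $\QNC^1$;
\item closed circuits of polynomial size compute it on a single output qubit, with error at most $1/3$, under every noise of rate $p$.
\end{enumerate}
\end{theorem}

The implication from 2 to 1 is due to \cite{ABIN}. Both theorems are proved in Section~\ref{sec:appl}.

\subsection{Weights and branches}

We count faults with weight enumerators, as in \cite{NP}. An event concerning $F$ has \emph{weight} at most $w$, and \emph{lives on} a set $\Omega$ of locations, if it forces $F$ to contain a member of some family of subsets $A\subset\Omega$ with $\sum_Ap^{|A|}\le w$. Its probability is then at most $w$. Weights add under unions. They multiply under intersections of events that live on disjoint sets.

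A quantity is \emph{small} if it is bounded by a function of $p$ alone that tends to zero with $p$. The letter $q$ denotes a small quantity which may change from line to line, and $p$ is always taken sufficiently small. Throughout,
\[
M=2^j
\]
is a parameter that will be chosen of order $L$. Note that a factor $M^{O(1)}$ can be absorbed in $q^M$.

Suppose a subcircuit performs a prescribed operation on boundedly many qubits, outside an event of small weight living on its own locations. We then treat it as a single location, which only replaces $p$ by $q$ in our estimates. In particular we may use a fixed finite list of gates on boundedly many qubits. Their decompositions into two-qubit gates define $\mathcal G$.

For fixed $F$, the circuit and the environment evolve isometrically. We call their joint state the \emph{global vector}. Certain registers \emph{hold $\varphi$ up to errors} of a given kind if the global vector has the form
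\begin{equation}\label{eq:hold}
\sum_E E\varphi\otimes\gamma_E ,
\end{equation}
where the $E$ are operators of that kind and the $\gamma_E$ are vectors of all remaining systems. To \emph{read} a qubit means that it is afterwards used only in classical reversible gates or as a control. All measurements mentioned below are readings, preceded by a change of basis if necessary. Since \eqref{eq:hold} is a linear condition, we may expand all faults in Pauli operators, expand all read or discarded qubits in the computational basis, and verify it for one term at a time. We call these terms \emph{branches}. In a branch, a qubit that has been read is a classical bit, which faults may flip.

\subsection{Strategy}

An error probability $q^M$ calls for codes of length $M^{O(1)}$, and reading such a code takes time $O(j)$. We cut the computation into \emph{rounds} of $j$ layers and simulate each round in depth $O(j)$. A round consumes a state that does not depend on the data. Its preparation takes time $O(M)$, but the preparations for different rounds overlap in time, so this delay is paid once. The total depth is then $O(d+M)$.

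\section{Preparation of encoded states}\label{sec:prep}

The proofs for this section are given in Appendix~\ref{app:prep}.

\subsection{Long wires and bundles}

\begin{lemma}\label{lem:wire}
For every $\tau$ there is a circuit of depth $\tau$ and size $O(\tau^4)$ that transmits one qubit unchanged outside an event of weight $O(p)$, uniformly in $\tau$.
\end{lemma}

Whenever a qubit has to wait, we use such a \emph{long wire} and count it as one location. All waiting times will be $O(M)$.

Let $b=15^5$ and $\theta=1/(10b)$. A \emph{bundle} is a set of $M$ classical wires. It \emph{carries} the bit $v$ if at most a fraction $\theta$ of its wires differ from $v$.

\begin{lemma}\label{lem:bundle}
The following circuits exist, with size $M^{O(1)}$.
\begin{enumerate}
\item For a Boolean function of at most $b$ variables, a circuit of constant depth from bundles to two bundles. Outside an event of weight $q^M$, if the value of the function is determined by those inputs that carry a bit, then both outputs carry this value.
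\item An \emph{injection} of one bit into a bundle, and an \emph{ejection} of the bit carried by a bundle onto one wire. Both have depth $O(j)$ and are correct outside an event of small weight.
\item An \emph{agreement} circuit of depth $O(M)$ on one bundle. Outside an event of weight $q^M$, its output carries a bit whatever the input is, and carries $v$ if the input does.
\end{enumerate}
\end{lemma}

By part 1, Boolean circuits of bounded fan-in and fan-out run on bundles with constant slowdown.

\subsection{Encoded blocks}

Let $Q$ be the five-fold concatenation of the $15$-qubit Reed--Muller code. It is a CSS code of length $b$ that corrects $121$ errors. The gates $X$, $Z$, $\CNOT$, $\CZ$ and $\CCZ$ are transversal, and so is $S=\mathrm{diag}(1,\mathrm i)$ up to inversion; see \cite{PR}. A \emph{block of level $i$} encodes one qubit in the $i$-fold concatenation of $Q$, and consists of $b$ blocks of level $i-1$. Blocks have level $j$ unless stated otherwise, and $\Enc$ denotes the encoding of each qubit in a block.

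A set of positions in a block of level $0$ is \emph{$r$-sparse} if it is empty. In a block of level $i$, it is $r$-sparse if it is so in all but at most $r$ of the $b$ sub-blocks; compare \cite{AB}. By induction, the union of an $r$-sparse and an $r'$-sparse set is $(r+r')$-sparse. Suppose the positions are marked by events of small weight living on disjoint sets. The weight $w_i$ of the event that the marked set is not $1$-sparse at level $i$ obeys $w_{i+1}\le b^2w_i^2$, so that
\begin{equation}\label{eq:sparse}
w_i\le q^{2^i}.
\end{equation}
An \emph{$r$-sparse error} is a Pauli operator whose support is $r$-sparse in every block.

\begin{lemma}\label{lem:block}
Let some blocks hold $\Enc\varphi$ up to $100$-sparse errors, where $\|\varphi\|=1$.
\begin{enumerate}
\item The logical $Z$ or $X$ of a block can be measured into a bundle, outside an event of weight $q^M$.
\item A block can wait and then undergo a Pauli operator specified by bundles. Outside an event of weight $q^M$, this adds a $1$-sparse error.
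\item A block can be unencoded to a bare qubit. This qubit is free of error outside an event of small weight that lives on the unencoding circuit.
\item Replacing $\varphi$ by a unit vector $\tilde\varphi$ in \eqref{eq:hold} changes the global vector by $\|\varphi-\tilde\varphi\|$ in norm. The outcomes in part 1 have the Born distribution of $\varphi$.
\end{enumerate}
The circuits in parts 1--3 have size $M^{O(1)}$ and, apart from the wait, depth $O(j)$.
\end{lemma}

Call a state \emph{simple of width $w$} if it is obtained from a product of real states on at most nine qubits each, by a circuit of $X,H,S,\CNOT,\CCZ$ gates of width $w$ and depth $O(j^2)$. Work qubits that return to $\ket0$ are omitted.

\begin{proposition}\label{prop:prep}
Let $\varphi$ be simple of width $w$. There is a circuit of depth $O(M)$ and size $wM^{O(1)}$ whose output holds $\Enc\varphi'$ up to $10$-sparse errors, outside an event of weight $wq^M$. Here $\varphi'$ is a fixed unit vector with $\|\varphi'-\varphi\otimes\alpha\|\le we^{-M}$ for some state $\alpha$ of auxiliary qubits.
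\end{proposition}

\section{Reduction of a round to a single phase}\label{sec:phase}

There is no noise in this section, and all polynomials are over $\F_2$.

\subsection{Setup and statement}

A \emph{formula} is a binary tree of additions and multiplications. It is \emph{constant-free} if all its leaves are variables; the empty formula stands for zero.

\begin{proposition}\label{prop:phase}
Let $V$ be a circuit of $H$ and $\CCZ$ gates of depth $k$ on $w$ qubits. There exist a state $\Phi$ of three registers $\mathsf{in}$, $\mathsf{out}$, $\mathsf{aux}$, polynomials $f_1,\dots,f_{2w}$ in the basis labels $z$ of $\mathsf{aux}$, and Pauli operators $P(y,s)$ with the following property. Measure a state $\psi$ and $\mathsf{in}$ in the Bell basis, with outcome $y\in\F_2^{2w}$. Apply the phase
\begin{equation}\label{eq:phase}
\ket z\mapsto(-1)^{\sum_iy_if_i(z)}\ket z
\end{equation}
to $\mathsf{aux}$, and measure $\mathsf{aux}$ in the $X$ basis, with outcome $s$. Then $\mathsf{out}$ is left in a multiple of $P(y,s)V\psi$. Moreover:
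\begin{enumerate}
\item each $f_i$ has a constant-free formula of depth $O(k)$, and each variable occurs $2^{O(k)}$ times in all these formulas together;
\item $P(y,s)$ is computed by a Boolean circuit of bounded fan-in and fan-out, of depth $O(k)$ and size $w2^{O(k)}$;
\item $\Phi$ is prepared by a circuit of $X,H,\CNOT,\CCZ$ gates of depth $O(k^2)$ and width $w2^{O(k)}$.
\end{enumerate}
\end{proposition}

\subsection{Networks}

A \emph{network} is a directed acyclic graph with two distinguished vertices $\alpha,\omega$, whose edges are labelled by variables or by $1$. If $A$ is its matrix of labels, then the entries of $T=(1+A)^{-1}$ are sums over paths of products of labels. The \emph{value} of the network is $T_{\alpha\omega}$. We use three operations.
\begin{itemize}
\item Two disjoint networks are \emph{added} by means of new vertices $\alpha,\omega$ and edges $\alpha\to\alpha_i$, $\omega_i\to\omega$ labelled $1$.
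\item They are \emph{multiplied} by joining $\omega_1$ to $\alpha_2$ through a new vertex, with labels $1$, and taking $\alpha=\alpha_1$, $\omega=\omega_2$.
\item A network is \emph{extended} by a vector $s$ of new variables indexed by its vertices. A new $\omega$ with an edge labelled $s_v$ from each vertex $v$ gives the value $(Ts)_\alpha$. Symmetrically, a new $\alpha$ gives the value $(s^\top T)_\omega$.
\end{itemize}
The empty graph has \emph{rank} $0$. A graph has rank at most $\kappa+1$ if deleting at most one vertex leaves a disjoint union of two graphs of rank at most $\kappa$. A graph of rank $\kappa$ has fewer than $2^\kappa$ vertices, and each of our operations raises the rank by at most $2$.

\begin{lemma}\label{lem:formula}
The value of a network of rank $\kappa$ has a formula of depth $O(\kappa)$.
\end{lemma}

See Appendix~\ref{app:phase} for the proof. The next lemma applies a $\CZ$ gate controlled by the value of a network, by means of a phase that is only linear in the labels.

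\begin{lemma}\label{lem:gadget}
Let $u,u',s,s'$ be vectors indexed by the vertices of a network, and let $x,x'\in\F_2$. Up to a factor independent of $x$ and $x'$,
\begin{equation}\label{eq:gadget}
\sum_{u,u'}(-1)^{u'^\top(1+A)u+xu_\alpha+x'u'_\omega}\,(-1)^{s\cdot u+s'\cdot u'}
=(-1)^{T_{\alpha\omega}xx'+(Ts')_\alpha x+(s^\top T)_\omega x'}.
\end{equation}
\end{lemma}

\begin{proof}
Let $e_v$ be the coordinate vectors. The sum over $u'$ forces $u=T(x'e_\omega+s')$. The remaining exponent is $(xe_\alpha+s)^\top T(x'e_\omega+s')$.
\end{proof}

We read \eqref{eq:gadget} as a \emph{gadget} on two data qubits with basis labels $x,x'$. Auxiliary qubits $u,u'$ start in $\ket+$, undergo the first phase on the left, and are measured in the $X$ basis with outcomes $s,s'$.

\subsection{Removing the adaptivity}

\begin{proof}[Proof of Proposition~\ref{prop:phase}]
Let $\mathsf{in}$ and $\mathsf{out}$ start as $w$ Bell pairs. After the Bell measurement, $\mathsf{out}$ contains $X^aZ^{a'}\psi$, where the bits of the \emph{frame} $(a,a')$ are those of $y$. We go through the layers of $V$, keeping a network for every bit of the frame. Initially it is a single edge. A gate $H$ is applied to $\mathsf{out}$, and exchanges two bits of the frame. For a gate $\CCZ$ on qubits $1,2,3$, the phase that we need on $\mathsf{out}$ has exponent
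\[
(x_1+a_1)(x_2+a_2)(x_3+a_3)=x_1x_2x_3+\sum_{\rm cyclic}a_1x_2x_3+\sum_{\rm cyclic}a_2a_3x_1+a_1a_2a_3 .
\]
We apply $\CCZ$ and the three gadgets given by the networks of $a_1,a_2,a_3$. The terms linear in $x$ go into the frame. Thus $a'_1$ is increased by $a_2a_3$ and by the values of two extended networks, and similarly for $a'_2,a'_3$. The final frame defines $P(y,s)$, and the qubits of all gadgets form $\mathsf{aux}$.

The only operations that depend on $(y,s)$ are the phases $(-1)^{\xi u'_vu_{v'}}$ for edges $v\to v'$ labelled by a variable $\xi$. They are diagonal on $\mathsf{aux}$ and commute with all other gates. Let $\Phi_0$ be the state obtained by omitting these phases and all measurements. Let $\mu_\xi(z)$ be the sum of the monomials $u'_vu_{v'}$ over the edges labelled $\xi$ in all gadgets. We have shown that $\mathsf{out}$ is left in a multiple of $P(y,s)V\psi$ if, after the Bell measurement, we apply to $\mathsf{aux}$ the functional
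\begin{equation}\label{eq:bra}
\sum_z(-1)^{\sum_iy_i\mu_{y_i}(z)+s\cdot R(z)}\bra z,\qquad\text{where}\quad R(z)_l=z_l+\mu_{s_l}(z).
\end{equation}
The outcome $s_l$ only labels edges in gadgets of later layers. Hence $R$ is triangular, and is a permutation of the basis. Set $\Phi=R\Phi_0$ and $f_i=\mu_{y_i}\circ R^{-1}$. Then \eqref{eq:bra} is $R$, followed by \eqref{eq:phase}, followed by the $X$ measurement with outcome $s$. The bounds 1--3 are checked in Appendix~\ref{app:phase}.
\end{proof}

\section{The twisted cylinder}\label{sec:cyl}

\subsection{Mathematical description}

Let $G=\mathrm{GL}_3(\F_2)$, whose elements we store in registers of nine qubits, and let $t\in G$ be an involution. Let $N=2^h\ge4$, and let $K$ be a large constant to be fixed below. For $0\le\ell\le h$ consider the square lattice
\[
\Lambda_\ell=\Z_{2NK^\ell}\times\{0,\dots,2(2K)^\ell\}.
\]
The cylinder $\Lambda_0$ is a thin ring, while the height of $\Lambda_h$ equals its circumference. Edges are oriented to the right or upwards. Each edge and each square is attached to its lower left vertex, and distances are measured in the maximum norm. An error is \emph{on} a set of vertices if it acts on the edges attached to them.

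The bottom row contains the $N$ \emph{arcs} $[2iK^\ell,(2i+1)K^\ell]$, $i\in\Z_N$, and the top row contains the single arc $[0,K^\ell]$. The vertices of the arcs are \emph{pinned}. A labelling of the edges by $G$ is \emph{admissible} if the product around each square is $1$ and the edges inside the arcs have label $1$. As usual, an edge traversed backwards contributes the inverse of its label. Let $g_i$, $1\le i\le N$, be the product along the bottom row from arc $i-1$ to arc $i$. Let $a$ be the product along the vertical line above the origin. We write $\ket{g,a}_\ell$ for the normalised uniform superposition of admissible labellings with given $g=(g_1,\dots,g_N)$ and $a$. These vectors span the \emph{code} on $\Lambda_\ell$.

For $\ell\ge1$, the \emph{cell} of $(i,i')\in\Lambda_{\ell-1}$ is the part of $[Ki,K(i+1))\times[2Ki',2K(i'+1))$ that lies in $\Lambda_\ell$.

\begin{lemma}\label{lem:geom}\hfill
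\begin{enumerate}
\item Every $(g,a)\in G^{N+1}$ occurs. Given uniform superpositions over $G$ as ancillas, a classical reversible circuit of depth $O(h)$ and size $N^{O(1)}$ maps $\ket{g,a}$ to $\ket{g,a}_h$.
\item For $\ell\ge1$, a circuit maps $\ket{g,a}_\ell$ to $\ket{g,a}_{\ell-1}$ tensored with a fixed product state. Each of its gates acts within a cell and the adjacent cells, and its number of layers is an absolute constant.
\item A circuit of constant depth and range maps $\ket{g,a}_0$ to $\ket g\ket{a,a}$ tensored with a fixed product state, where $g_i$ sits on the bottom edge from $2i-1$ to $2i$.
\end{enumerate}
\end{lemma}

\begin{lemma}\label{lem:local}
Let $r\ge3$, $K\ge100r$ and $\ell\ge1$. There is a circuit on $\Lambda_\ell$, whose depth, range and finite list of gates depend only on $r$, with the following property. If the input holds a code state up to errors on $D\subset\Lambda_\ell$, then in the absence of faults the output holds the same state up to errors on
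\[
\{v:\ \text{there are two points of $D$, more than $r$ apart, within distance $25r$ of $v$}\}.
\]
\end{lemma}

Code states may be entangled with other systems, here and below. Both lemmas are proved in Appendix~\ref{app:cyl}.

\subsection{Twisting and dismantling the cylinder}

Write $\chi^\to$ and $\chi^\uparrow$ for the labels of the two edges attached to a vertex of $\Lambda_h$. The \emph{twist} replaces them by
\begin{equation}\label{eq:twist}
\tilde\chi^\to(i,i')=\chi^\to(i+i',i'),\qquad
\tilde\chi^\uparrow(i,i')=\chi^\to(i+i',i')\,\chi^\uparrow(i+i'+1,i').
\end{equation}
It consists of multiplications on disjoint pairs of registers, followed by a renaming of the registers. The product around a new square is conjugate to the product around an old one. The bottom and top rows are unchanged, because the height equals the circumference. Hence the twist permutes the admissible labellings. The new vertical line above the origin is a staircase that winds once around the old cylinder, so the twist acts as
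\[
\ket{g,a}_h\mapsto\ket{g,\,g_1\cdots g_N\,a}_h .
\]
Define the isometry $\Cyl\ket g=(\ket{g,1}_h-\ket{g,t}_h)/\sqrt2$. On the span of the $\ket g$ with $g_1\cdots g_N=t^f$, $f\in\{0,1\}$, define $\Theta\ket g=(-1)^f\ket g$. The twist maps $\Cyl\psi$ to $\Cyl\Theta\psi$.

\begin{proposition}\label{prop:cyl}
For a suitable $K$, there is a circuit of depth $O(h)$ and size $N^{O(1)}$ with the following property. Its inputs are $\Cyl\psi$, with $\psi$ in the domain of $\Theta$, and $N^{O(1)}$ copies of a classical bit $y$. Each input qubit may be corrupted by an event of small weight, and these events live on disjoint sets of earlier locations. Then its $N$ output registers hold $\Theta^y\psi$ up to errors on a set $D\subset\Z_N$ determined by $F$ and $y$. For each $y$, the events $i\in D$ have small weight, and live on disjoint sets for indices more than a fixed constant apart.
\end{proposition}

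\begin{proof}
Controlled by $y$, swap each edge register into a second copy of the lattice. Twist the second copy, and swap back, again controlled by $y$. Each swap uses its own copy of $y$. For fixed $y$, a vertex of the first lattice now carries an error only if an input or a location on the route of its own registers was corrupted. By \eqref{eq:twist} these routes are disjoint for different vertices. We thus have $\Cyl\Theta^y\psi$ up to errors on a set $D_h$, where the events $v\in D_h$ have small weight and live on disjoint sets. We regard the locations in these sets as situated at $v$.

For $\ell=h,\dots,1$, apply Lemma~\ref{lem:local} and then Lemma~\ref{lem:geom}(2), and discard everything except the edges of $\Lambda_{\ell-1}$. The \emph{image} of a vertex or location is the vertex of $\Lambda_{\ell-1}$ whose cell contains it. Choose an absolute constant $\rho\ge2$ such that the circuit of Lemma~\ref{lem:geom}(2) spreads errors by at most $\rho-1$ cells. Put $r=2\rho+2$. Then take $K$ larger than $100r$ and than the light cone of the circuit of Lemma~\ref{lem:local}.

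Suppose the errors before step $\ell$ are on $D_\ell$. Commute the faults of this step to its end. We see that the errors after the step are on the set $D_{\ell-1}$ of vertices $v\in\Lambda_{\ell-1}$ that have, within distance $\rho$,
\begin{itemize}
\item the image of a faulty location of this step, or
\item the images of two points of $D_\ell$ that are more than $r$ apart.
\end{itemize}
We claim that the event $v\in D_\ell$ lives on locations whose iterated images in $\Lambda_\ell$ lie within distance $\rho+1$ of $v$. This holds for $\ell=h$. It passes from $\ell$ to $\ell-1$ because points within distance $\rho+1<K$ have equal or adjacent images. The two events in the second alternative therefore live on disjoint sets, and the largest weight $w_\ell$ of an event $v\in D_\ell$ satisfies
\[
w_{\ell-1}\le c\,(p+w_\ell^2),
\]
with $c$ depending only on $K$. It follows that $w_\ell\le\max(w_h,2cp)$ for all $\ell$, once this maximum is at most $1/(2c)$.

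Finally apply Lemma~\ref{lem:geom}(3), which spreads errors and faults over a bounded distance. In the error-free state, all registers other than $g_1,\dots,g_N$ are in a fixed state, the two copies of $a$ being in $(\ket{1,1}-\ket{t,t})/\sqrt2$. We discard them.
\end{proof}

\begin{remark}
The coarse graining shrinks the height twice as fast as the circumference, so the ring is reached in $\log_2N$ steps. It also shrinks all distances, so a correction of fixed range suffices at each step. The outputs are unprotected. This will be harmless, since we only use them through the majority of $M$ measurements.
\end{remark}

\section{Application to general circuits}\label{sec:appl}

We first simulate one round.

\begin{proposition}\label{prop:round}
Let $V$ be a circuit of $H$ and $\CCZ$ gates of depth $j$ on $w$ qubits. There exist a simple state $\hat\Phi$ of width $wM^{O(1)}$, and a circuit of depth $O(j)$ and size $wM^{O(1)}$, with the following property. Let the input hold $\Enc\psi\otimes\Enc\hat\Phi$, up to errors that are $11$-sparse on the first factor and $10$-sparse on the second. Then, outside an event of weight $wq^M$, the output holds $\Enc V\psi$ up to $11$-sparse errors.
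\end{proposition}

\begin{proof}
Apply Proposition~\ref{prop:phase} with $k=j$. Let $E_{\alpha\beta}(f)\in G$ be the elementary matrix with off-diagonal entry $f$ in position $(\alpha,\beta)$, and let $t=E_{13}(1)$. For distinct $\alpha,\beta,\gamma$ we have
\[
E_{\alpha\gamma}(f+f')=E_{\alpha\gamma}(f)E_{\alpha\gamma}(f'),\qquad
E_{\alpha\gamma}(ff')=\big(E_{\alpha\beta}(f)E_{\beta\gamma}(f')\big)^2 .
\]
As in \cite{BC}, induction on the formula for $f_i$ gives a word of length $M^{O(1)}$,
\[
t^{f_i(z)}=\prod_m t_m^{\,z_{l(m)}},
\]
in which each $t_m$ is an involution. For each letter $m$ of each word, adjoin to $\Phi$ a group of $M$ \emph{shares}, in the uniform superposition of all $(\sigma_1,\dots,\sigma_M)$ with $\sigma_1+\dots+\sigma_M=z_{l(m)}$. If these shares are measured in the $X$ basis, all $M$ outcomes equal one bit $s_m$, and the effect on $\mathsf{aux}$ is the phase $(-1)^{s_mz_{l(m)}}$.

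Store a share $\sigma$ of the letter $m$ as $t_m^\sigma\in G$. List the shares of the $i$-th word in order, and pad the list with identities to a length $N=M^{O(1)}$ that is a power of two. The product of the list is $t^{f_i(z)}$. Apply $\Cyl$ to each of the $2w$ lists. The result is $\hat\Phi$. It is simple by Proposition~\ref{prop:phase}(1),(3) and Lemma~\ref{lem:geom}(1).

The round consists of four stages, each of depth $O(j)$.
\begin{enumerate}
\item Perform the Bell measurement on the data and $\mathsf{in}$, by transversal $\CNOT$ gates and Lemma~\ref{lem:block}(1). This gives bundles carrying $y$.
\item Unencode the qubits of the cylinders. Copy the bundle carrying $y_i$ along a binary tree and eject each copy. Apply Proposition~\ref{prop:cyl} to the $i$-th cylinder. This performs \eqref{eq:phase} and returns the shares, up to errors on the sets $D$.
\item Convert the shares back to qubits and read them in the $X$ basis. Measure the logical $X$ of each block of $\mathsf{aux}$.
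\item Add to the outcome of each $z_l$ the bits $s_m$ with $l(m)=l$. This gives $s$. Compute $P(y,s)$ on bundles and undo it on $\mathsf{out}$ by Lemma~\ref{lem:block}(2).
\end{enumerate}
It remains to justify the use of $s_m$ in stage 4. Suppose more than $\theta M$ shares of one letter lie in $D$. Among them we can choose $\Omega(M)$ that are far enough apart for their events to live on disjoint sets. The weight of this event, summed over both values of $y_i$, is at most $2^{M+1}q^{\Omega(M)}$, which is again of the form $q^M$. Otherwise, expand the errors on $D$ in Pauli operators. They can only flip outcomes in $D$, so the $M$ outcomes form a bundle carrying $s_m$. In every branch, Proposition~\ref{prop:phase} now shows that $\mathsf{out}$ holds $\Enc V\psi$, with one further $1$-sparse error. We have excluded $wM^{O(1)}$ events of weight $q^M$.
\end{proof}

Approximating each gate of $U$ separately would destroy the constant overhead. We use instead the following lemma, proved in Appendix~\ref{app:appl}. Write $Z_\vartheta=\mathrm{diag}(1,e^{\mathrm i\vartheta})$.

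\begin{lemma}\label{lem:angles}
Let $W$ be a circuit of depth at most $M$ on $n<e^{2M}$ qubits, made of gates $H$, $\CNOT$ and $Z_\vartheta$ with arbitrary angles. There exist a circuit $W'$ of $H$ and $\CCZ$ gates, of depth $O(M)$ and width $nM^{O(1)}$, a simple state $\alpha$ of width $nM^{O(1)}$ and a state $\alpha'$ such that, for all unit vectors $\psi$,
\[
\|W'(\psi\otimes\alpha)-W\psi\otimes\alpha'\|\le2\sqrt n\,e^{-M}.
\]
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:depth}]
Let $M$ be the least power of two above $C_0L$, for a large constant $C_0$. Up to a phase, every two-qubit gate is a product of boundedly many gates $H$, $\CNOT$ and $Z_\vartheta$. Cut the resulting circuit into $O(1+d/M)$ segments of depth at most $M$, and apply Lemma~\ref{lem:angles} to each. Cut each $W'$ into $O(M/j)$ rounds of depth $j$.

Prepare $\Enc\ket{0^n}$ by Proposition~\ref{prop:prep}, and turn it into $\Enc\ket x$ by transversal $\CNOT$ gates from copies of the input. Run the rounds by Proposition~\ref{prop:round}. The states $\alpha$ and $\hat\Phi$ are supplied by Proposition~\ref{prop:prep}, each preparation being started so that it ends when its output is needed. The auxiliary blocks of a preparation or segment are discarded at its end. Finally measure the $n$ data blocks into bundles, which are the output groups. The depth is
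\[
O(M)+O(1+d/M)\cdot O(M/j)\cdot O(j)=O(d+M).
\]
At any time $O(M)$ preparations are in progress, so the width is $nM^{O(1)}$.

The excluded events have total probability at most $nd\,q^M$. Fix $F$ outside them. At the end of each preparation and of each segment, in chronological order, use Lemma~\ref{lem:block}(4) to replace the logical state by the exact product state that it approximates. Since the evolution is isometric, this changes the final global vector by at most $ndM^{O(1)}e^{-M}$. In the modified evolution the data blocks end up holding $\Enc U\ket x$ up to $11$-sparse errors. By Lemma~\ref{lem:block}(4), its output has exactly the desired distribution. The total error is at most $nd\,(q^M+M^{O(1)}e^{-M})$, which is less than $\varepsilon$ if $C_0$ is large.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:closed}]
As in \cite{ABIN}, replace each late preparation by a ternary tree of reversible majority gates whose leaves are prepared in the first layer. The output of a node is wrong only if the node is faulty or two of its inputs are wrong. The recursion $w\mapsto O(p)+3w^2$ shows that the root is wrong with weight $O(p)$. Each tree therefore counts as a single preparation, and Theorem~\ref{thm:depth} applies with a smaller $p_0$. Faults on discarded qubits only affect the vectors $\gamma_E$ in \eqref{eq:hold}. The size is multiplied by $2^{O(d+L)}$, which proves the first statement.

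For a family in $\QNC^1$, reduce the error to $1/10$ by a constant number of repetitions. Apply the first statement with $\varepsilon=1/10$, and eject the relevant output bundle. The size is polynomial and the error is at most $1/5+q\le1/3$.

Conversely, let each qubit be replaced by a maximally mixed one with probability $p/2$ after each layer. This is a noise of rate $p$. It is proved in \cite{ABIN} that after $\tau$ layers of a closed circuit on $w$ qubits, the entropy of the state is then at least $w-w(1-p/2)^\tau$ bits. By subadditivity, the output qubit has entropy at least $1-w(1-p/2)^\tau$. An error of at most $1/3$ therefore forces $\tau=O(\log w)$. A noiseless circuit simulates each layer of this noise in constant depth with ancillas, so the family is in $\QNC^1$.
\end{proof}

\section{Concluding remarks}

The entropy bound of \cite{ABIN} gives a closed noisy computer of polynomial size a logarithmic lifetime. Theorem~\ref{thm:closed} shows that, for weak noise, a constant fraction of this time is available for arbitrary quantum computation. The quantum picture thus agrees with the classical one, both for the depth overhead and for the power of closed circuits.

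We have made no attempt to optimise the constants, and the threshold that comes out of the proof is far too small to be of practical use. The construction depends on long-range gates, in particular for the twist \eqref{eq:twist}. Its width overhead is polylogarithmic, and we do not know whether the depth and width overheads can be made constant together for wide circuits.

\appendix

\section{Proofs for Section~\ref{sec:prep}}\label{app:prep}

\paragraph{Proof of Lemma~\ref{lem:wire}}
For bounded $\tau$, let the qubit idle. Otherwise encode it in the five-qubit code, send each of the five qubits through two consecutive long wires of length at most $\tau/2$, and then correct and unencode. The lengths are chosen so that the total depth is $\tau$. If the shorter wires fail with weight $w$, the new one fails with weight at most $cp+10(2w)^2$. This is at most $w$ for $w=2cp$ and small $p$. The size is multiplied by about $10$ when $\tau$ doubles. \qed

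\paragraph{Proof of Lemma~\ref{lem:bundle}}
We use bundles of all sizes $m=1,2,4,\dots,M$, and restore them with expanders as in \cite{Pip}. For a suitable constant $\Delta$ and each $m$, there is a $\Delta$-regular bipartite multigraph on $m+m$ vertices whose normalised second singular value $\lambda$ satisfies $25\lambda^2\le\theta/4$; take a power of an expander \cite{HLW}. Suppose a fraction $\phi$ of the inputs equal $1$, and let $\phi_i$ be this fraction among the neighbours of output $i$. Then $\sum_i(\phi_i-\phi)^2\le\lambda^2m/4$, so
\begin{equation}\label{eq:sampler}
|\phi_i-\phi|<1/10\qquad\text{for all but $\theta m/4$ outputs $i$.}
\end{equation}
A \emph{restoring step} computes the majority of the neighbours of each output. Keeping half of the outputs, or computing each twice, it can also halve or double the bundle. In this step, and in the other steps below, there are $O(m)$ locations, each of which influences $O(1)$ outputs. We say that a step \emph{fails} if at least $\gamma m$ of its locations are faulty, where the constant $\gamma>0$ is so small that fewer faults change at most $\theta m/4$ outputs. Failure has weight $2^{O(m)}p^{\gamma m}=q^m$. If at least $3m/5$ inputs equal $v$ and a restoring step does not fail, its output carries $v$.

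For part 1, apply the function wire by wire and restore twice in parallel. Without faults, at most $b\theta M=M/10$ wires are wrong before restoring. For part 2, double or halve $j$ times; the weight is at most $\sum_mq^m$.

For part 3 we use the recursive phase king method \cite{BGP}; see \cite{ACLNP} for a closely related noisy circuit. Let $\mathcal A_1$ be the empty circuit. The circuit $\mathcal A_m$ consists of two consecutive \emph{phases}. In a phase, a copy of the input is halved, passed through $\mathcal A_{m/2}$, and doubled; call the result the \emph{proposal}. Meanwhile the input waits in long wires. Output $i$ is then set to $1$ if $\phi_i\ge3/4$, to $0$ if $\phi_i\le1/4$, and to wire $i$ of the proposal otherwise. A restoring step ends the phase.

Suppose no step outside the recursive calls fails. If the input of a phase carries $v$, so does its output, by \eqref{eq:sampler}, whatever the proposal is. If the recursive call of a phase succeeds, then its output carries a bit. Indeed, for $\phi\ge3/5$ the proposal carries $1$, and $\phi_i>1/2$ for the outputs in \eqref{eq:sampler}. The case $\phi\le2/5$ is symmetric. In the remaining case these outputs all follow the proposal. Hence one successful call out of two is enough, and the weight of failure satisfies $w_m\le cq^m+w_{m/2}^2$ with $w_1=0$ and $c\ge1$. By induction $w_m\le\frac12(4cq)^m$. The depth satisfies $\tau_m=2\tau_{m/2}+O(1)$, so it is $O(m)$, and the size is polynomial. \qed

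\paragraph{Proof of Lemma~\ref{lem:block}}
For part 1, read and inject each qubit. Then evaluate the tree of classical decoders of $Q$, using one gate of Lemma~\ref{lem:bundle}(1) for each node. By \eqref{eq:sparse} we may assume that the positions where reading or injection fails form a $1$-sparse set. In a branch, the bundles at the leaves therefore carry the bits of a codeword outside a $101$-sparse set. By induction on the level, a node below which this set is $101$-sparse has at most $101$ children that do not carry the right value, and so it carries the right value itself. Projecting a block on one codeword is, up to a scalar, the same as projecting the logical qubit on the corresponding outcome.

For part 2, give each position its own copies of the bundles, eject them, and apply controlled Pauli gates. Then use \eqref{eq:sparse}.

For part 3, correct and unencode $Q$ level by level, starting with the smallest sub-blocks and discarding the syndromes. Mark a node of the tree if its circuit is faulty or if two of its children are marked. The recursion $w\mapsto O(p)+b^2w^2$ shows that the root is marked with small weight. Fix a $100$-sparse input error. We claim that the output of a node is free of error if the node is unmarked and the input error is $100$-sparse below it. This follows by induction, since all but at most $101$ children of such a node have the same property.

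Without faults, and keeping the syndromes, the last circuit is an isometry that maps $E\Enc\varphi$ to $\varphi\otimes\sigma_E$, with $\sigma_E$ independent of $\varphi$. Hence $\varphi\mapsto\sum_EE\Enc\varphi\otimes\gamma_E$ is an isometry, which gives the first claim of part 4. Apply this isometry to the components of $\varphi$ with definite outcomes. The noisy measurement takes each of them isometrically into the subspace where the bundles carry that outcome. This gives the second claim. \qed

\paragraph{Proof of Proposition~\ref{prop:prep}}
\emph{Step 1: a circuit that tolerates one fault.} The Bell state encoded in two copies of $Q$ is proportional to $\sum_{c\in\mathcal C}\ket c$ for a subspace $\mathcal C\subset\F_2^{2b}$. We distil it in the manner of \cite{LZhB}. Prepare nine copies from $\ket0$, $\ket+$ and $\CNOT$, in three groups of three. In each group, apply transversal $\CNOT$ gates from the first copy to the other two, and measure these in the $Z$ basis. If the two outcomes agree modulo $\mathcal C$, shift the first copy by one of them. Then treat the three first copies in the same way, with the $X$ and $Z$ bases exchanged and $\mathcal C^\perp$ in place of $\mathcal C$. Defer all corrections to the end, and call this circuit $\Gamma$.

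If just one copy in a group has a Pauli error, the output of the group has no $X$ error. Indeed, an $X$ error on the first copy shifts both outcomes and is corrected, while a nontrivial one on another copy makes them disagree. A fault in the transversal part leaves an error at one position. Likewise, the second stage removes an arbitrary $Z$ error on one of its inputs, and it does not move $X$ errors to other positions. Thus one faulty operation in $\Gamma$ leaves an error on at most one output qubit.

\emph{Step 2: encoded Bell pairs.} We construct non-adaptive Clifford circuits $\mathcal B_i$ with two blocks of level $i$ as output. Outside an event of weight $w_i\le q^{2^i}$, the output is the encoded Bell state, up to a $1$-sparse error and a Pauli frame computed from the measurement record. The circuit $\mathcal B_0$ prepares a bare Bell pair.

To obtain $\mathcal B_{i+1}$, insert an identity operation on every wire of $\Gamma$, including the output wires. Following \cite{Kn}, replace each resulting wire segment by a teleportation through its own copy of $\mathcal B_i$. One block of this copy, the tail, is given to the operation at which the segment begins. The other, the head, is given to the operation at which it ends, or is an output. A gate is applied transversally to its heads, which are then measured transversally in the Bell basis with its tails. A measurement is applied transversally to its head. A preparation measures its tail in the $Z$ or $X$ basis. We subtract the effect of the frames of level $i$ from the outcomes and decode them. The logical outcomes determine the byproducts of teleportation and the corrections of $\Gamma$. Together with the frames on the output heads, they give the new frame.

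Call a segment bad if its $\mathcal B_i$ fails, and an operation bad if the positions of its faults are not $1$-sparse. A good operation whose segments are good sees $5$-sparse errors, so its outcomes are decoded correctly. In a branch, even a bad segment yields the Bell state up to some Pauli operator. It can therefore only falsify logical outcomes at its two ends, and corrupt its head if this is an output. One of its ends is an inserted identity. Hence a single bad segment or operation amounts to one faulty operation of $\Gamma$, or to one corrupted output. By Step 1, all output sub-blocks but one then have $1$-sparse errors. With $\delta_i=q^{2^i}$ from \eqref{eq:sparse}, we get $w_{i+1}+\delta_{i+1}\le c(w_i+\delta_i)^2$, and the bound on $w_i$ follows.

All bare Bell pairs in $\mathcal B_j$ can be created at once, and each qubit takes part in at most one operation of one level. So $\mathcal B_j$ has constant depth and size $M^{O(1)}$. Each level adds $O(j)$ to the depth of the computation of the frame, which thus has depth $O(j^2)$ and size $M^{O(1)}$. Inject every measurement outcome and apply the agreement circuit. Outside an event of weight $q^M$, all these bundles carry bits. A wrong bit comes from a failed injection, and counts as a faulty measurement in $\mathcal B_j$. Compute the frame on bundles and undo it by Lemma~\ref{lem:block}(2). Then measure the logical $X$ of one block and correct the other. This produces $\Enc\ket+$ up to $3$-sparse errors, in depth $O(M)$.

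\emph{Step 3: logical gates.} An \emph{$H$-step} applies a transversal $\CZ$ between a data block and a new $\Enc\ket+$, measures the logical $X$ of the data block, and applies the corresponding logical $X$ correction to the new block. It has depth $O(j)$ and implements $H$. The new block receives a $5$-sparse error from its preparation, the gates and the correction. From the old block it only inherits $Z$ errors, at the positions of old $X$ errors. After two consecutive $H$-steps, the errors are therefore $10$-sparse.

Implement $H$ by three $H$-steps. Implement every other gate, and the identity, transversally, followed by two $H$-steps on each block. Starting from $10$-sparse errors, a transversal gate leaves $31$-sparse errors, so every measured block satisfies the hypothesis of Lemma~\ref{lem:block}. The states $\Enc\ket+$ are prepared in advance, and one $H$-step gives $\Enc\ket0$. A circuit of width $w$ and depth $O(j^2)$ is thus simulated in depth $O(M+j^3)=O(M)$, outside an event of weight $wq^M$.

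\emph{Step 4: real states.} To prepare $\sum_v\beta_v\ket v$ on at most nine qubits, we use an inequality test as in \cite{SLSB}. Take the uniform superposition over $v$ and over integers $0\le u<2^{cM}$. Multiply by the sign of $\beta_v$, compute a flag for $u<2^{cM}|\beta_v|$, and apply $H$ to all qubits of $u$. Call it a success if the flag is set and $u=0$. The successful component is a fixed positive multiple of $\sum_v(\beta_v+O(2^{-cM}))\ket v$. Run $c'M$ copies, and coherently move the register $v$ of the first successful copy to the output. For large constants $c,c'$, the result is within $e^{-M}$ of the desired state tensored with a state of the other qubits. This circuit has depth $O(j)$ and size $M^{O(1)}$, and we include it in the circuit simulated in Step 3. \qed

\section{Proofs for Section~\ref{sec:phase}}\label{app:phase}

\paragraph{Proof of Lemma~\ref{lem:formula}}
We prove the bound for $B(\xi,\eta)=\xi^\top T\eta$, where the entries of $\xi$ and $\eta$ are variables or constants. Let $v$ be the deleted vertex. Let $B'$ be the same form for the graph without $v$; it is the sum of the forms of two graphs of lower rank. A path visits $v$ at most once, so
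\[
B(\xi,\eta)=B'(\xi,\eta)+\big(\xi_v+B'(\xi,A_{\cdot v})\big)\big(\eta_v+B'(A_{v\cdot},\eta)\big).
\]
The arguments of $B'$ are again vectors of variables or constants. Each unit of rank therefore adds at most $4$ to the depth. \qed

\paragraph{The bounds in Proposition~\ref{prop:phase}}
Each layer raises the ranks of the frame networks by $O(1)$. All networks thus have rank $O(k)$ and size $2^{O(k)}$. By Lemma~\ref{lem:formula}, each bit of $P(y,s)$ has a formula of depth $O(k)$. A variable only occurs in frames in its forward light cone, which contains at most $3^k$ qubits. It is therefore needed $2^{O(k)}$ times, and can be copied in depth $O(k)$. This proves 2.

Assign the variables $y_i$ to layer $0$, and $z_l,s_l$ to the layer of their gadget. A new variable labels one edge, and each layer uses each network a bounded number of times. So for a variable $\xi$ of layer $\tau$,
\[
\mu_\xi=\Sigma_1+(\Sigma_2+(\Sigma_3+\cdots)),
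\]
where $\Sigma_\delta$ is a sum of at most $c^\delta$ products of two coordinates of layer $\tau+\delta$. If $\zeta=R(z)$, then $z_l=\zeta_l+\mu_{s_l}(z)$. Substituting repeatedly gives constant-free formulas in $\zeta$ for the coordinates of $z$ and for the $f_i$. Their largest depth $d_\tau$ in layer $\tau$ satisfies $d_k=0$ and $d_\tau\le\max_{\delta\ge1}(c'\delta+d_{\tau+\delta})$. Hence $d_0\le c'k$. The variables of $f_i$ belong to gates in the forward light cone of $y_i$, so each occurs in at most $2\cdot3^k$ of the $f_i$. This proves 1.

The quadratic phases of one layer involve each qubit $2^{O(k)}$ times. They are applied in depth $O(k)$ by copying the basis labels, applying the phases in parallel, and uncopying. The map $R$ is applied by adding $\mu_{s_l}(z)$ to $z_l$ for the layers $1,\dots,k$ in this order, each again in depth $O(k)$. This proves 3. \qed

\section{Proofs for Section~\ref{sec:cyl}}\label{app:cyl}

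\paragraph{Proof of Lemma~\ref{lem:geom}}
In each case we exhibit a bijection between two descriptions of the admissible labellings $\chi$. It is implemented by adding the new description bitwise to fresh registers, and then adding the old description, recomputed from the new one, to the old registers. A bijection maps uniform superpositions to uniform superpositions.

For part 1, let $\eta_v$ be the product along the path from the origin that runs right along the bottom row and then up to $v$. Then $\chi_{uv}=\eta_u^{-1}\eta_v$, except on horizontal edges entering column $0$, where $\chi_{uv}=\eta_u^{-1}g_1\cdots g_N\eta_v$. We have $\eta=g_1\cdots g_i$ on the bottom arc $i$ for $0\le i<N$, and $\eta=a$ on the top arc. Conversely, any $(g,a)$ and any values of $\eta$ at the unpinned vertices define an admissible labelling in this way. In both directions we compute $N^{O(1)}$ products of $N^{O(1)}$ elements of $G$, which takes depth $O(h)$.

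For part 2, identify a vertex of $\Lambda_{\ell-1}$ with the lower left corner of its cell. Label each edge of $\Lambda_{\ell-1}$ by the product $\bar\chi$ along the straight path between its ends. This labelling is admissible and has the same $(g,a)$. Let $\eta_v$ be the product from the corner of the cell of $v$ to $v$, first right and then up. Then $\eta=1$ at corners. Also $\eta=1$ at pinned vertices, since arcs begin and end at corners. We have $\chi_{uv}=\eta_u^{-1}\eta_v$ within a cell, and $\chi_{uv}=\eta_u^{-1}\bar\chi_e\eta_v$ between cells joined by the coarse edge $e$. Conversely, these formulas define an admissible $\chi$ for every admissible $\bar\chi$ and arbitrary values of $\eta$ at the other vertices. In both directions, the registers of a cell are computed from those of that cell and its neighbours. We use one gate per cell, and schedule the gates by a colouring with an absolute number of colours.

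For part 3, all bottom vertices of $\Lambda_0$ are pinned, and the bottom labels are $1,g_1,1,g_2,\dots$. Let $\eta_v$ be the product along the vertical path from the bottom row to $v$. The bottom labels and $\eta$ determine $\chi$ locally. The only constraint on $\eta$ above the bottom row is that it equals $a$ at both vertices of the top arc. \qed

\paragraph{Proof of Lemma~\ref{lem:local}}
A \emph{gauge transformation} acts by $\chi_{uv}\mapsto\gamma_u^{-1}\chi_{uv}\gamma_v$, where $\gamma=1$ at pinned vertices. It fixes register contents that are not in $G$. The \emph{checks} are the following commuting projectors: for each square, the projector on labels in $G$ with product $1$; for each edge in an arc, the projector on the label $1$; and for each unpinned vertex, the average of the gauge transformations at that vertex. Code states satisfy all checks. A check at $v$ acts on edges attached within distance $1$ of $v$.

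Let $B$ be a ball of radius $4r$. Its \emph{rim} consists of its vertices that have a neighbour outside $B$. Since $K\ge100r$, the ball is a rectangle, its rim is connected, and it meets at most one arc. If it meets an arc, then this arc reaches the rim. Let $\Pi$ be the product of the checks of the squares, edges and vertices contained in $B$. We claim that
\begin{equation}\label{eq:KL}
\Pi E\Pi\in\mathbb C\,\Pi
\end{equation}
for every operator $E$ on edges of $B$ that do not touch the rim.

It suffices to treat $E=\ket{\chi'}\bra\chi$, where $\chi,\chi'$ are admissible labellings of the edges of $B$ that agree along the rim. Choose a vertex $v_0$ of the rim, pinned if $B$ meets an arc. We can write $\chi_{uv}=\eta_u^{-1}\eta_v$ and $\chi'_{uv}=\eta_u'^{-1}\eta'_v$ with $\eta_{v_0}=\eta'_{v_0}=1$. Both $\eta$ and $\eta'$ equal $1$ at the pinned vertices of $B$, and they agree on the rim. The gauge transformation $\gamma=\eta^{-1}\eta'$ thus takes $\chi$ to $\chi'$ and changes no edge outside $B$. It is absorbed by $\Pi$, so $\Pi E\Pi=\Pi\ket\chi\bra\chi\Pi$. The same construction relates any two admissible labellings of $B$ by a gauge transformation at vertices of $B$. Conjugating by it shows that $\Pi\ket\chi\bra\chi\Pi$ does not depend on $\chi$. The sum of these operators over $\chi$ is $\Pi$, which proves \eqref{eq:KL}.

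By the Knill--Laflamme theorem \cite{KL}, \eqref{eq:KL} gives a \emph{recovery}: a unitary on the support of $\Pi$ and on ancillas that maps $E\psi\otimes\ket0$ to $\psi\otimes\sigma_E$ for all such $E$ and all $\psi$ in the range of $\Pi$. Up to translation there are finitely many kinds of balls, in a number depending only on $r$.

Our circuit measures all checks into ancillas. A vertex is \emph{violated} if one of its checks fails. It is a \emph{leader} if it is violated and precedes, in a fixed order, all other violated vertices within distance $10r$. The circuit applies the recovery for the ball around each leader. These recoveries have disjoint supports, and the depth and range of the circuit depend only on $r$.

Expand the error in products of single-edge operators, and fix the outcomes of the checks. Only checks within distance $1$ of $D$ can fail or change the vector. Call $u\in D$ \emph{isolated} if no point of $D$ is at a distance in $(r,20r]$ from $u$. For such $u$, the errors and check projectors near $u$ combine to an operator $E_u$ within distance $r+2$ of $u$. All other errors and nontrivial projectors, and the recoveries that they trigger, act at distance more than $10r$ from $u$. If no vertex near $u$ is violated, the vector lies in the range of the projector $\Pi$ for the ball around $u$, and $E_u$ acts as a scalar by \eqref{eq:KL}. Otherwise there is exactly one leader near $u$. The edges on which $E_u$ acts lie within distance $2r+4<4r$ of it, so its recovery removes $E_u$. All remaining errors lie within distance $5r$ of non-isolated points of $D$, which proves the lemma. \qed

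\section{Proofs for Section~\ref{sec:appl}}\label{app:appl}

\paragraph{Proof of Lemma~\ref{lem:angles}}
We combine angle doubling \cite{VMC} with an asynchronous schedule, in the spirit of \cite{BS}. An \emph{attempt} with angle $\vartheta$ applies $\CNOT$ from a data qubit to an ancilla $Z_\vartheta\ket+$ and reads the ancilla. The two outcomes have probability $1/2$ whatever the data are. Up to a phase, they apply $Z_\vartheta$ (success) and $Z_{-\vartheta}$ respectively. Attempts with angles $\vartheta,2\vartheta,4\vartheta,\dots$, continued until the first success, therefore implement $Z_\vartheta$ exactly.

View $W$ as a directed acyclic graph. Replace each rotation by a ladder with $10M$ stations and $10M$ return nodes. Station $i$ makes the $i$-th attempt. It sends the qubit to return node $i$ on success, and to station $i+1$ otherwise; the last station keeps the qubit if it fails. Return node $i$ passes any qubit it receives to return node $i-1$, and the first return node passes it to the next gate. Give every edge a data qubit and a flag that shows whether the edge is occupied. In one \emph{tick}, every node whose required inputs are present performs its operation and moves the qubits to its outgoing edges.

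The graph has bounded degree, so a tick is a circuit of constant depth with fresh ancillas. It needs only $H$ and classical reversible gates. For a conditional $H$, conditionally swap the qubit into an ancilla, apply $H$ there, and swap it back. Classical reversible gates are made from $H$, $\CCZ$ and ancillas $\ket0$, $\ket1$. Let $W'$ consist of $20M$ ticks, and let $\alpha$ be the product state of all ancillas. It is simple, since $Z_\vartheta\ket+$ is proportional to $HS^3(\cos\frac\vartheta2\ket0+\sin\frac\vartheta2\ket1)$.

With infinite ladders, the numbers $\nu$ of attempts at different rotations are independent, with $\Pr(\nu=i)=2^{-i}$ and $\mathbb E(3/2)^\nu=3$. Put $\nu=1$ for the other gates. Each gate takes at most $2\nu$ ticks. The computation therefore finishes, without exhausting a ladder, if $\sum\nu\le10M$ along every path from an input to an output of $W$. There are at most $n2^M$ such paths. By Markov's inequality, the probability $\delta$ of not finishing is at most
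\[
n\,2^M\,3^M(2/3)^{10M}\le ne^{-2M}.
\]
Different sequences of outcomes leave orthogonal records. In a finished run the output edges contain $W\psi$, and the state of all other qubits does not depend on $\psi$. Hence $W'(\psi\otimes\alpha)$ is the sum of $\sqrt{1-\delta}\;W\psi\otimes\alpha'$, for a fixed state $\alpha'$, and an orthogonal vector of norm $\sqrt\delta$. Its distance from $W\psi\otimes\alpha'$ is at most $\sqrt{2\delta}$. \qed

\end{document}
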